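\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=2.8cm,vmargin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\oo}{\mathcal O}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\n}{\mathfrak n}
\newcommand{\E}{\mathfrak E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\bH}{\mathbf H}
\newcommand{\bE}{\mathbf E}
\newcommand{\bF}{\mathbf F}
\newcommand{\DD}{\mathbb D}
\newcommand{\sV}{\mathsf V}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\ncQuot}{ncQuot}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PE}{PE}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{tr}
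\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\title{Virtual coherent cohomology of the Quot scheme of points on $\C^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We lift the Magnificent Four formula, in every rank, from Euler characteristics to complexes. Non-commutative nested Quot schemes identify the virtual cohomology of the Quot scheme of points on $\C^4$, with its tautological insertion, with the tensor product of one universal complex and its Grothendieck dual. The cohomology of the universal complex is a symmetric algebra on vector fields and one-forms. This gives a Borel--Weil--Bott theorem for the Quot scheme and a new proof of the formula of Kool and Rennemo. The full cohomology is not the symmetric algebra that the formula suggests. It becomes a symmetric algebra when the insertion is deformed by a homogeneous matrix of polynomials with nonzero determinant. This lifts the Nekrasov, Awata--Kanno and tetrahedron instanton formulas simultaneously.
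\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Many closed formulas for $K$-theoretic virtual invariants of Hilbert schemes of points come from one device. The Hilbert scheme is cut out of a smooth non-commutative Hilbert scheme by commutators, and its virtual structure sheaf becomes an explicit complex there. Okounkov \cite{Ok} used this on $\C^3$, and Fasola, Monavari and Ricolfi \cite{FMR} extended his result to Quot schemes. Minddal \cite{Mi} constructed a nested version of the ambient space and used it to factor the virtual Euler characteristic of the nested Hilbert scheme on $\C^2$.

On $\C^4$, Kool and Rennemo represented the virtual structure sheaf of Oh and Thomas \cite{OT} by a spinor complex. They proved the Magnificent Four formula conjectured by Nekrasov \cite{Ne} and by Nekrasov and Piazzalunga \cite{NP}.

\begin{theorem}[\cite{KR}]\label{KR}
The generating series of the twisted virtual Euler characteristics of $\Quot^n_r(\C^4)$, with the insertion of Nekrasov and Piazzalunga, is
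\[\PE\left(\frac{[t_1t_2][t_1t_3][t_2t_3][y]}{[t_1][t_2][t_3][t_4][y^{1/2}q][y^{1/2}q^{-1}]}\right),\]
where $[x]=x^{1/2}-x^{-1/2}$, $t_1t_2t_3t_4=1$ and $\PE$ is the plethystic exponential.
\end{theorem}

The specialization $y=t_4^r$ gives the formulas of \cite{Ok,FMR}. The specialization $y=\prod t_i^{r_i}$ gives the tetrahedron instanton formula of Fasola and Monavari \cite{FM}.

All of these are statements about Euler characteristics. A plethystic exponential is the character of a symmetric algebra, and the physics behind the formulas suggests that the cohomology groups themselves form one. In this paper we study these groups. Our results, stated precisely in Section~\ref{results}, can be summarized as follows.

\begin{theorem}
In every rank, the complexes whose Euler characteristics appear in Theorem~\ref{KR} factor as $\bH\otimes\DD\bH$. Here $\bH=\bigoplus_n\bH_n$ does not depend on the rank, $\DD$ is Grothendieck duality, and the framing groups act on $\DD\bH_m$ by the character $y^m$. The cohomology of $\bH$ is the symmetric algebra on one copy of
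\[\E=\operatorname{Vect}(\C^4)\oplus\Omega^1(\C^4)[1]\]
in each positive length.
\end{theorem}

The closest earlier work besides \cite{KR} is \cite{A4}. It constructs a Hall algebra for $\C^4$ and proves that it is the enveloping algebra of a BPS Lie superalgebra. That Lie superalgebra is expected there to lie in $E(5,10)$, the symmetry algebra of twisted supergravity in \cite{RSW}. We claim no novelty for the Hall product. Our description of the cohomology of $\bH$ is a PBW statement of the same kind, which we prove directly in the explicit form we need. Our main contribution concerns the tautological insertion and its deformations.

Several ideas in the proofs are borrowed. The stratification by the subspace generated by the framing is Reineke's \cite{Re}. The weight estimate for local cohomology is that of Teleman \cite{Te} and Halpern-Leistner \cite{HL}. The Magnificent Four lies exactly on the boundary of their vanishing range, and we identify the terms that survive. The correspondences are modelled on \cite{KS}. The Hodge-theoretic input is due to Saito \cite{Sa1,Sa2}, Davison and Meinhardt \cite{DM} and Davison \cite{Da1,Da2}.

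\section{The results}\label{results}
Let $V=\C^n$, $G=\GL(V)$ and $\g=\mathfrak{gl}(V)$. Let $X_n=\C^4\otimes\g$ be the space of quadruples $(x_1,\dots,x_4)$ of matrices, and put $M_n=X_n/\!\!/G$ and $W=\tr(x_1[x_2,x_3])$. The \emph{spinor complex} is the $2$-periodic complex
\[\cC_n=\oo_{X_n}\otimes\wedge^\bullet(\g^{3})^\vee,\qquad Q=dW\wedge{}+\iota .\]
Its sections are differential forms in $x_1,x_2,x_3$ depending polynomially on $x_4$, and $\iota$ is contraction with $([x_1,x_4],[x_2,x_4],[x_3,x_4])$. Despite this description, $\cC_n$ is $\SL_4$-equivariant (Lemma~\ref{spinor}). We set
\[\bH_n=\Gamma(X_n,\cC_n)^G .\]
This is a complex of finitely generated $\oo(M_n)$-modules. We write $\DD\bH_n$ for its Grothendieck dual on $M_n$.

Let $R$ and $R'$ be vector spaces of dimension $r\geq1$, and let $\beta=\det R'\otimes(\det R)^{-1}$. Put $X_n^f=X_n\times\Hom(R,V)$. A point $(x,v)\in X_n^f$ is \emph{stable} if the image of $v$ generates $V$ under the $x_i$. The quotient of the stable locus by $G$ is the smooth variety $\ncQuot^n_r$, which is projective over $M_n$ and carries a tautological bundle $\cV$. We study
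\[\bF_n=\bigoplus_{b\geq0}\bF_n^b,\qquad \bF_n^b=R\Gamma\big(\ncQuot^n_r,\ \cC_n\otimes\wedge^b(\cV^\vee\otimes R')\big),\]
where $\wedge^b$ has the parity of $b$. The cohomology sheaves of $\cC_n$ are supported on $\Quot^n_r(\C^4)$. Up to a sign and a character, the $K$-theory class of $\cC_n\otimes\wedge^\bullet(\cV^\vee\otimes R')$ is the class used in \cite{KR}.

\begin{theorem}\label{main}
If $r\nmid b$, then $\bF_n^b$ is acyclic. For $0\leq m\leq n$, the non-commutative nested Quot scheme induces an isomorphism
\[\bH_{n-m}\otimes\DD\bH_m\otimes\beta^m\ \xrightarrow{\ \sim\ }\ \bF_n^{rm}\]
in the derived category of $2$-periodic complexes of $\oo(M_n)$-modules. It is equivariant for $\SL_4\times\GL(R)\times\GL(R')$.
\end{theorem}

We grade $\bH_n$ by polynomial degree minus $n^2$. In $\E$, polynomial vector fields are even, polynomial one-forms are odd, and an element with coefficients of degree $e$ has degree $e-1$. Let $\E_k$ be a copy of $\E$ in length $k$. Symmetric and exterior powers are taken in the super sense.

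\begin{theorem}\label{fock}
There is an isomorphism of representations of $\SL_4$, preserving length, degree and parity,
\[\bigoplus_{n\geq0}H(\bH_n)\cong\Sym\Big(\bigoplus_{k\geq1}\E_k\Big).\]
\end{theorem}

By local duality, the cohomology of $\DD\bH_m$ with support at the origin is the graded dual of $H(\bH_m)$. In this sense both factors in Theorem~\ref{main} are symmetric algebras. The ordinary cohomology of $\DD\bH$ behaves differently. The symmetric algebra suggested by Theorem~\ref{KR} would be $\wedge^2\E\oplus\E[1]$ in length two, but the second summand cancels against part of the first.

\begin{prop}\label{two}
Up to a shift of degree, $H(\DD\bH_2)$ is the kernel of a surjection $\E\otimes\E\to H(\bH_2)$. Its graded dimension is $\dim\wedge^2\E-\dim\E$.
\end{prop}

We do not have a closed formula for the dimensions of $H(\DD\bH_m)$ when $m\geq3$. Such cancellations disappear once the insertion is deformed. Let $R$ and $R'$ be graded, and let
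\[\varphi:R'\to R\otimes\C[x_1,\dots,x_4]\]
have degree zero. Lift its entries to non-commutative polynomials by symmetrization. Then $\sigma=\varphi(x)v$ is a section of $\Hom(R',\cV)$. Let $\bF_n^\varphi$ be defined like $\bF_n$, with contraction by $\sigma$ added to the differential. The cohomology sheaves are now supported on the Quot scheme of the sheaf $\operatorname{coker}\varphi$.

\begin{theorem}\label{deformed}
Suppose that $f=\det\varphi$ is nonzero. Then the restriction $H(\bH_n)\to H(\bF_n^\varphi)$ is surjective, and there is an isomorphism preserving length, degree and parity
\[\bigoplus_{n\geq0}H(\bF^\varphi_n)\cong\Sym\Big(\bigoplus_{k\geq1}\E_k/f^k\E_k\Big).\]
It can be chosen equivariant for any reductive subgroup of $\SL_4\times\GL(R)\times\GL(R')$ preserving $\varphi$ and the gradings.
\end{theorem}

For $\varphi=x_4\cdot\mathrm{id}$, the Euler characteristics give the Nekrasov and Awata--Kanno formulas. For diagonal $\varphi$ with entries among $x_1,\dots,x_4$, they give the tetrahedron instanton formula.

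The undeformed theorem has the following two consequences.

\begin{corollary}
Let $\lambda$ be a partition with $\lambda_1\leq r$. Then $R\Gamma(\ncQuot_r^n,\cC_n\otimes S_\lambda\cV^\vee)$ is acyclic unless $\lambda$ is a rectangle $(r^m)$. In that case $\SL(R)$ acts trivially on its cohomology.
\end{corollary}
\begin{proof}
By the Cauchy formula, $\wedge^\bullet(\cV^\vee\otimes R')=\bigoplus_\lambda S_\lambda\cV^\vee\otimes S_{\lambda^t}R'$. By Theorem~\ref{main}, $\GL(R)\times\GL(R')$ acts on $H(\bF_n)$ through powers of $\beta$.
\end{proof}

\begin{corollary}
Let $T\subset\SL_4$ be the diagonal torus and let $y$ be the character of $\beta$. Then $\sum_n\chi_T(\bF_n)(y^{-1/2}q)^n$ is the series of Theorem~\ref{KR}.
\end{corollary}
\begin{proof}
All the cohomology modules are supported on $\Sym^n\C^4$, which has a single $T$-fixed point. So their equivariant Euler characteristics are rational functions, and $\DD$ acts on these by $t\mapsto t^{-1}$. The character of $\E$ is
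\[e(t)=\frac{\sum_i(t_i^{-1}-t_i)}{\prod_i(1-t_i)}=\frac{[t_1t_2][t_1t_3][t_2t_3]}{[t_1][t_2][t_3][t_4]},\]
and $e(t^{-1})=-e(t)$. Theorems~\ref{main} and~\ref{fock} give
\[\sum_n\chi_T(\bF_n)q^n=\PE\left(e(t)\Big(\frac q{1-q}-\frac{yq}{1-yq}\Big)\right).\]
Now replace $q$ by $y^{-1/2}q$.
\end{proof}

\section{Preliminaries}
\subsection{Notation and conventions}
Unless a $\mathbb Z$-grading is specified, a complex is a $2$-periodic complex of equivariant quasi-coherent sheaves. The cohomology functors we use have finite cohomological dimension. Hence such a functor vanishes on a complex as soon as it vanishes on each term. The dual $\DD$ is computed with a bounded injective resolution of the dualizing complex. On a smooth variety of dimension $d$ this complex is $\omega[d]$.

Direct sum gives finite maps $M_k\times M_l\to M_{k+l}$. We use them to regard tensor products over $\C$ as modules over $\oo(M_{k+l})$.

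\emph{Degree} always refers to the following grading, and we say \emph{cohomological degree} for the other one. The entries of the $x_i$ have degree $1$, and constant sections of $\cC_n$ have degree $-n^2$. The coordinates $V^\vee\otimes R$ on $\Hom(R,V)$ have the degrees of $R$. The exterior generators $V^\vee\otimes R'$ have the degrees of $R'$ minus $2$. A class in the $i$-th cohomology of a sheaf receives an additional $2i$. All differentials then have degree $2$. When no $\varphi$ is present, $R$ and $R'$ are placed in degree zero.

\subsection{The spinor complex}
The following description is the one underlying \cite{KR}.

\begin{lemma}\label{spinor}
The complex $\cC_n$ is equivariant for $G$, for $\SL_4$ and for the translations $x_i\mapsto x_i+c_i\,\mathrm{id}$. It is acyclic away from the commuting locus, and $\cC_n^\vee\cong\cC_n[n]$. If $x_i$ has weight $t_i$ under $T$, then $dx_i$ has weight $t_it_4$ and the form $1$ has weight $t_4^{-n^2}$. In particular $\bH_1=\E$.
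\end{lemma}
\begin{proof}
The wedge product and the trace form make $\wedge^2\C^4\otimes\g$ a quadratic space. For $A\in\g$ and a cyclic permutation $(i,j,k)$ of $(1,2,3)$, let $e_j\wedge e_k\otimes A$ act on $S_\g=\wedge^\bullet(\g^3)^\vee$ by wedging with $\tr(A\,dx_i)$. Let $e_i\wedge e_4\otimes A$ act by contraction with $A$ in the $x_i$-direction. This makes $S_\g$ the spinor module. The differential $Q$ is Clifford multiplication by
\[s=\sum_{i<j}e_i\wedge e_j\otimes[x_i,x_j].\]
The section $s$ is invariant under $G$, $\SL_4$ and translations, and the action of $\SL_4$ lifts to the spin group. Multiplication by a nonzero isotropic vector is exact. The spinor module is self-dual up to the parity shift $3n^2\equiv n$. Invariance of $Q$ determines the weight of $dx_i$, and self-duality determines the weight of $1$. For $n=1$ we have $Q=0$, the even spinors have weights $t_i^{-1}$, and the odd spinors have weights $t_i$.
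\end{proof}

\subsection{Hodge modules and vanishing cycles}\label{hodge}
The facts in this subsection are used only in Section~\ref{calc}. For a filtered left $D$-module $(\mathcal M,F)$ on a smooth variety $U$, let $\Gr_q\mathcal M$ be the graded de Rham complex with $\Omega^p_U\otimes\gr^F_{p-q}\mathcal M$ in cohomological degree $p$. For complexes of mixed Hodge modules we normalize so that $\Gr_q\Q_U=\Omega_U^q[-q]$. The functor $\Gr=\bigoplus_q\Gr_q$ commutes with projective direct images and with external products \cite{Sa1,Sa2}.

For a function $W$ on $U$, let $\cB=\bigoplus_{j\geq0}\oo_U\partial_t^j\delta$ be the direct image of $\oo_U$ under the graph embedding, with $F_j\cB=\bigoplus_{i\leq j}\oo_U\partial_t^i\delta$. Let $\sV^\alpha$ be the Kashiwara--Malgrange filtration, indexed so that $\partial_tt-\alpha$ is nilpotent on $\gr_\sV^\alpha$. The vanishing cycles are $\phi=\bigoplus_{-1<\alpha\leq0}\gr_\sV^\alpha\cB$, with the induced filtration $F$. We use the following properties from \cite[\S3]{Sa1} and \cite[\S2]{Sa2}.
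\begin{enumerate}
\item[(V1)] For $\alpha<1$, the map $\partial_t:F_j\gr^\alpha_\sV\to F_{j+1}\gr_\sV^{\alpha-1}$ is bijective.
\item[(V2)] The module $\gr^F\sV^\alpha\cB$ is coherent over $\gr^F\sV^0D_{U\times\C}$, and $\gr^F\phi$ is coherent over $\Sym T_U$.
\item[(V3)] The functor $\mathcal M\mapsto F_j\sV^\alpha\mathcal M$ is exact on mixed Hodge modules on $U\times\C$.
\end{enumerate}

Now let $Y=\g^3$. For $N\geq n$, let $U_N$ be the non-commutative Quot scheme of three matrices and $N$ framing vectors. It has a projective map $\nu:U_N\to Y/\!\!/G$, and $W$ is a function on it. Write $u=\Q(-1)[-2]$. As $N\to\infty$, the complexes $\nu_*\phi\otimes u^{-n^2}$ stabilize in each bounded range of perverse degrees to a complex $\Phi_n$. With the Hall product, $\Phi=\bigoplus_n\Phi_n$ is an algebra for convolution along direct sum. This is the relative cohomological Hall algebra of \cite{DM}; see \cite{Da3} for its formulation in the derived category. Let $\Delta_k:\C^3\to\mathfrak{gl}_k^3/\!\!/\GL_k$ be the inclusion of the scalar matrices.

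\begin{theorem}\label{cited}\leavevmode
\begin{enumerate}
\item[(a)] \textup{(\cite[Theorems A and C]{DM}, \cite[Theorem 5.1]{Da1})} The Hall product induces an isomorphism of monodromic mixed Hodge complexes
\[\Sym\Big(\bigoplus_{k\geq1}\Delta_{k*}\Q_{\C^3}\otimes u^{-1}\Q[u]\Big)\xrightarrow{\ \sim\ }\Phi .\]
In particular, $\Phi$ is pure and has trivial monodromy.
\item[(b)] \textup{(\cite[Theorem B]{Da2})} The algebra $\bigoplus_nH^\bullet(\Phi_n)$ is generated by $H^\bullet(\Phi_1)$.
\end{enumerate}
\end{theorem}

\section{The non-commutative nested Quot scheme}
In this section $\varphi$ is arbitrary, and $\varphi=0$ is allowed. We omit it from the notation. Let
\[\cF_n=\cC_n\otimes\wedge^\bullet(V^\vee\otimes R')\]
be the complex on all of $X_n^f$ whose differential is $Q$ plus contraction with $\sigma$. Put $\bE_n=\Gamma(X_n^f,\cF_n)^G$.

\begin{lemma}\label{centre}
We have $\bE_n=\bH_n$, and it lies in exterior degree $b=0$.
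\end{lemma}
\begin{proof}
The centre of $G$ acts trivially on the sections of $\cC_n$ over $X_n$. It acts with strictly negative weights on the non-constant part of $\Sym(V^\vee\otimes R)\otimes\wedge^\bullet(V^\vee\otimes R')$.
\end{proof}

\subsection{Constructions}
Let $P\subset G$ be the stabilizer of a flag. Write $\p$ for its Lie algebra, $\n$ for the nilradical and $\mathfrak l=\p/\n$. Define
\begin{equation}\label{spinmap}
S_{\mathfrak l}\otimes\det(\g/\p)^{-3}\longrightarrow S_\g
\end{equation}
as follows. Pull a form back from $\mathfrak l^3$ to $\p^3$, extend it to $\g^3$, and wedge it with the top conormal form of $\p^3\subset\g^3$. This map is injective and $P$-equivariant.

Over $\C^4\otimes\p$ it commutes with $Q$. Indeed, $W|_{\p^3}$ is pulled back from $\mathfrak l^3$, and the vector defining $\iota$ is tangent to $\p^3$. The image of \eqref{spinmap} is the subspace annihilated by $\wedge^2\C^4\otimes\n$, and the map intertwines Clifford multiplication by $\wedge^2\C^4\otimes\mathfrak l$. Since $\SL_4$ has no nontrivial characters, Schur's lemma shows that the map is $\SL_4$-equivariant.

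Now take a flag $V'\subset V''\subset V$ with successive quotients of dimensions $k,l,m$. Put
\[X_\p^f=(\C^4\otimes\p)\times\Hom(R,V'').\]
Passing to the associated graded, and forgetting the flag, give maps
\[\rho:X^f_\p\to X_k\times X_l^f\times X_m,\qquad \varpi:G\times_PX_\p^f\to X_n^f .\]
The map $\rho$ induces a smooth morphism of quotient stacks. The map $\varpi$ is projective, of relative dimension $-c$ with $c=3\dim\n+rm$. Its relative canonical bundle is
\[\omega_\varpi=\det(\g/\p)^3\otimes\det\Hom(R,V/V'').\]
For $m=0$, the part of this correspondence lying over the stable locus is the \emph{non-commutative nested Quot scheme}. When $r=1$ it is the scheme $\operatorname{ncNHilb}^{(l,k)}(\mathbb A^4)$ of \cite{Mi}.

For the insertion we use the analogue of \eqref{spinmap}. Lift an element of $\wedge^\bullet((V''/V')^\vee\otimes R')$ to $\wedge^\bullet((V/V')^\vee\otimes R')$ and wedge it with $\det((V/V'')^\vee\otimes R')$. This commutes with contraction by $\sigma$, because $\sigma$ takes values in $V''$ on $X_\p^f$. Together with \eqref{spinmap} it gives an injective chain map
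\begin{equation}\label{chain}
\rho^*(\cC_k\boxtimes\cF_l\boxtimes\cC_m)\otimes\beta^m\longrightarrow\varpi^*\cF_n\otimes\omega_\varpi[-c]=\varpi^!\cF_n .
\end{equation}
Pulling back along $\rho$, applying \eqref{chain} and taking the trace along $\varpi$, we obtain
\[a_{k,l,m}:\bH_k\otimes\bE_l\otimes\bH_m\otimes\beta^m\longrightarrow\bE_n .\]
The same construction without framing, for a flag of any length, gives the Hall product
\[\mu:\bH_{n_1}\otimes\dots\otimes\bH_{n_s}\to\bH_n .\]

These maps are $\oo(M_n)$-linear, equivariant and even. They also preserve degree. The matrix directions contribute $-4\dim\n$ through $\omega_\varpi$ and $6\dim\n$ through the trace. The sum $2\dim\n=n^2-k^2-l^2-m^2$ is absorbed by our normalization. The framing directions contribute exactly the degree of $\beta^m$. When $\varphi=0$, the map $a_{k,l,m}$ raises the exterior degree $b$ by $rm$.

\subsection{The stratification}
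Let $Z_n^j\subset X_n^f$ be the closed set where the subspace generated by the image of $v$ has codimension at least $j$. Let $\bE_n^{\geq j}$ be the invariant part of the cohomology of $\cF_n$ with support in $Z_n^j$. These complexes form a finite filtration of $\bE_n$. We write $\gr^j\bE_n$ for the cone of $\bE_n^{\geq j+1}\to\bE_n^{\geq j}$. Thus $\gr^0\bE_n=\bF_n$.

\begin{lemma}\label{assoc}
The map $a_{k,l,m}$ is filtered and sends the $j$-th step to the $(j+m)$-th step. Up to sign, and omitting identity factors, we have the following equalities of filtered maps:
\[a_{0,k+l,m}\,a_{k,l,0}=a_{k,l,m}=a_{k,l+m,0}\,a_{0,l,m},\qquad a_{0,l+m,m'}\,a_{0,l,m}=a_{0,l,m+m'}\,\mu .\]
\end{lemma}
\begin{proof}
Suppose that $v$ generates a subspace of codimension at least $j$ in $V''/V'$. Then it generates a subspace of codimension at least $j+m$ in $V$. So $\rho^{-1}Z_l^j\subset\varpi^{-1}Z_n^{j+m}$, and each step of the construction can be performed with supports.

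In each composite, the fibre product of the two correspondences is the correspondence of the common refinement of the two flags. The maps \eqref{chain} compose to the corresponding map for the refinement, up to the order of the conormal factors. The identities follow because the trace is compatible with composition and with smooth base change.
\end{proof}

\begin{prop}\label{strata}
The map $a_{0,n-m,m}$ induces an isomorphism
\[\bF_{n-m}\otimes\bH_m\otimes\beta^m\xrightarrow{\ \sim\ }\gr^m\bE_n .\]
\end{prop}
\begin{proof}
Take $V'=0$. Let $X^\circ\subset X_\p^f$ be the open set where $v$ generates $V''$. Then $S=G\times_PX^\circ$ is the preimage of $X_n^f\setminus Z_n^{m+1}$ under $\varpi$. On $S$, the subbundle $V''$ is the image of the evaluation map $\C\langle x_1,\dots,x_4\rangle\otimes R\otimes\oo\to V\otimes\oo$. So $\varpi$ restricts to a proper monomorphism, that is, a closed immersion $S\to X_n^f\setminus Z_n^{m+1}$. Its image is $Z_n^m\setminus Z_n^{m+1}$. Its normal bundle is
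\[N=\big(\C^4\otimes\g/\p\ \oplus\ \Hom(R,V/V'')\big)\big/(\g/\p),\]
which has rank $c=3m(n-m)+rm$.

The complex $\gr^m\bE_n$ is the invariant cohomology of $\mathcal H^c_S(\oo)\otimes\cF_n[-c]$. The pole order filtration of the latter has graded pieces
\[\Sym^iN\otimes\det N\otimes\cF_n|_S[-c],\qquad i\geq0 .\]
The piece $i=0$ is $\varpi^!\cF_n$, and its inclusion is the trace.

Let $\lambda$ be the cocharacter of $G$ with weight $0$ on $V''$ and weight $1$ on a complement. Let $L$ be its centralizer. The fixed locus of $\lambda$ in $X^\circ$ is $X^\lambda=(X_{n-m}^f)^{\mathrm{st}}\times X_m$, and $X^\circ\to X^\lambda$ is a vector bundle with fibre $\C^4\otimes\n$. The invariant cohomology of an equivariant bundle on $S$ is computed in three steps. One pushes it forward from $X^\circ$ to $X^\lambda$, takes Lie algebra cohomology of $\n$, and takes $L$-invariant cohomology on $X^\lambda$.

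Since $\n^\vee$ has weight $1$, the first two steps add only terms of higher $\lambda$-weight. Since $\lambda$ is central in $L$ and fixes $X^\lambda$, the last step sees only weight $0$. This has two consequences.
\begin{enumerate}
\item[(i)] A bundle whose weights along $X^\lambda$ are all positive has no invariant cohomology.
\item[(ii)] For a bundle of weight $0$ on $X^\lambda$, pullback along $\rho$ is an isomorphism on invariant cohomology.
\end{enumerate}

The bundle $N$ has weight $1$, so $\det N$ has weight $c$. The lowest weight of $S_\g$ is $-3m(n-m)$, and the lowest weight of $\wedge^\bullet(V^\vee\otimes R')$ is $-rm$. Hence all weights of $\det N\otimes\cF_n$ are nonnegative, and the part of weight $0$ is exactly the image of \eqref{chain}.

It follows that each term of the quotient of $\mathcal H_S^c(\oo)\otimes\cF_n[-c]$ by the image of \eqref{chain} has an exhaustive filtration by bundles of positive weight. By (i) this quotient has no invariant cohomology. By (ii) and the K\"unneth formula, the invariant cohomology of the image is $\bF_{n-m}\otimes\bH_m\otimes\beta^m$.
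\end{proof}

\section{Factorization of the virtual cohomology}
\subsection{The undeformed complex}
\begin{proof}[Proof of Theorem~\ref{main}]
Here $\varphi=0$, so everything is graded by $b$. We first show, by induction on $b$ and for all $n$, that $\bF_n^b$ is acyclic if $r\nmid b$, and that
\begin{equation}\label{free}
a_{n-l,l,0}:\bH_{n-l}\otimes\bF_l^{rl}\longrightarrow\bF_n^{rl}
\end{equation}
is an isomorphism if $b=rl$ with $l\leq n$. By Proposition~\ref{strata}, the part of $\gr^m\bE_n$ in exterior degree $b$ is
\begin{equation}\label{piece}
\bF_{n-m}^{\,b-rm}\otimes\bH_m\otimes\beta^m .
\end{equation}

For $b=0$ the pieces \eqref{piece} with $m>0$ vanish. So the restriction $\bH_n=\bE_n\to\bF_n^0$ is an isomorphism. This is \eqref{free} for $l=0$.

Let $b>0$. By Lemma~\ref{centre}, $\bE_n$ vanishes in exterior degree $b$. If $r\nmid b$, the pieces \eqref{piece} with $m>0$ are acyclic by induction. Hence so is the remaining piece $\bF_n^b$.

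If $b=rl$, consider the filtered map
\[a_{n-l,l,0}:\bH_{n-l}\otimes\bE_l\to\bE_n\]
in exterior degree $b$. Its source and target both vanish. For $m>l$, both $m$-th graded pieces vanish as well. For $1\leq m\leq l$, Proposition~\ref{strata} and Lemma~\ref{assoc} identify the map on $\gr^m$, up to sign, with
\[a_{n-l,l-m,0}:\bH_{n-l}\otimes\bF_{l-m}^{r(l-m)}\longrightarrow\bF_{n-m}^{r(l-m)}\]
tensored with $\bH_m\otimes\beta^m$. This is an isomorphism by induction. By the five lemma the map on $\gr^0$ is an isomorphism too, and this map is \eqref{free}.

It remains to identify $\bF_l^{rl}$. The variety $\ncQuot_r^l$ has dimension $3l^2+rl$ and canonical bundle $\det(\cV^\vee\otimes R)$. By the self-duality in Lemma~\ref{spinor},
\[\cC_l\otimes\det(\cV^\vee\otimes R')[rl]\cong\DD\cC_l\otimes\beta^l\]
on $\ncQuot^l_r$, up to a shift of degree. Grothendieck duality for the projective map $\ncQuot_r^l\to M_l$ gives
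\[\bF_l^{rl}\cong\DD\bF_l^0\otimes\beta^l\cong\DD\bH_l\otimes\beta^l.\qedhere\]
\end{proof}

\subsection{The deformed complex}
\begin{prop}\label{split}
If $f=\det\varphi\neq0$, then all connecting maps of the filtration of $\bE_n$ vanish on cohomology. Hence $H(\bH_n)$ has a filtration with graded pieces
\[H(\bF^\varphi_{n-m})\otimes H(\bH_m)\otimes\beta^m,\qquad 0\leq m\leq n,\]
and the quotient map to the piece $m=0$ is restriction to the stable locus.
\end{prop}
\begin{proof}
Let $D=\{f=0\}\subset\C^4$. The differential of $\cF_l$ is Clifford multiplication by $(s,\sigma)$, so $\cF_l$ is acyclic wherever this section is nonzero. A stable zero of the section is a quotient of $\operatorname{coker}\varphi$. Therefore $H(\bF_l^\varphi)$ is supported on $\Sym^lD$.

Let $g_m=\det f(x)\in\oo(M_m)$, for any non-commutative lift of $f$. On $\Sym^m\C^4$ it vanishes exactly at the cycles that meet $D$. The module $H(\bH_m)$ is finitely generated, supported on $\Sym^m\C^4$ and equivariant for translations. So its associated primes are translation invariant. Every cycle can be translated off $D$, and hence $g_m$ is a non-zero-divisor on $H(\bH_m)$.

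Let $T_m\subset\Sym^n\C^4$ be the closed set of cycles with at most $m$ points off $D$. By Proposition~\ref{strata},
\[H(\gr^m\bE_n)=H(\bF^\varphi_{n-m})\otimes H(\bH_m)\otimes\beta^m,\]
and this module is supported on $T_m$. An element supported on $T_{m-1}$ is supported on pairs of cycles whose second member meets $D$. It is therefore killed by a power of $1\otimes g_m$, so it is zero.

We now use descending induction on $m$. Suppose that $H(\bE_n^{\geq m})$ is an iterated extension of the modules $H(\gr^j\bE_n)$ with $j\geq m$. Then it has no nonzero element supported on $T_{m-1}$. The connecting map from $H(\gr^{m-1}\bE_n)$ to it is $\oo(M_n)$-linear, and its source is supported on $T_{m-1}$. So the connecting map is zero, and the hypothesis holds for $m-1$.
\end{proof}

\section{Hodge-theoretic calculations}\label{calc}
It remains to compute $H(\bH_n)$. We compare it with vanishing cycles by a spectral sequence. We then show that every class on the first page comes from the nested Quot scheme of complete flags, and therefore survives.

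\subsection{Reduction to three matrices}
Let $\mathbb T=(\C^*)^3$ scale $x_1,x_2,x_3$, so that $x_i$ and $dx_i$ have weight $t_i$. Then $W$ has weight $\kappa=t_1t_2t_3$. Consider a $p$-form of $\mathbb T$-weight $\omega$ that has degree $j$ in $x_4$. We assign to it
\[h=p+2j,\qquad w=\omega\kappa^{-p-j}.\]
The differential $Q$ raises $h$ by one and preserves $w$, so we regard $h$ as a cohomological degree.

The pair $(h,w)$ determines all the data in Theorem~\ref{fock}. The parity is that of $h$. The polynomial degree is $|w|+2h$, where $|w|$ is the total exponent of $w$. By Lemma~\ref{spinor}, the $T$-weight is $w\kappa^{n^2}$.

We give the symbol $u$ the bidegree $(2,\kappa^{-1})$ of $x_4$. Since $\bH_1=\Omega^\bullet(\C^3)[u]$, Theorem~\ref{fock} is equivalent to an isomorphism of bigraded vector spaces
\begin{equation}\label{goal}
\bigoplus_nH(\bH_n)\,u^{-n^2}\cong\Sym\Big(\bigoplus_{k\geq1}u^{-1}\Omega^\bullet(\C^3)[u]\Big),
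\end{equation}
compatible with length.

Let $K=(\Omega^\bullet_{U_N},dW\wedge)$, and put $w=\omega\kappa^{-p}$ on $\Omega^p$.

\begin{lemma}\label{approx}
For $N\gg h$ we have $H^h(\bH_n)\cong H^h(U_N,K)$, compatibly with $w$.
\end{lemma}
\begin{proof}
For a smooth $G$-variety $Z$ with an invariant function $W$, consider the Cartan complex
\[\cC_Z=(\Omega_Z^\bullet\otimes\oo(\g),\ dW\wedge{}+\iota),\]
where $\iota$ is contraction with the vector field of $x_4\in\g$. It is graded by $h\geq0$ and has locally free terms. For $Z=Y$ its invariant sections form $\bH_n$. The same holds for $Z=Y\times V^N$, by the argument of Lemma~\ref{centre}.

The unstable locus in $Y\times V^N$ has codimension at least $N-n+1$. Removing it therefore does not change $H^h$ when $N\gg h$. On the stable locus $G$ acts freely, and $(\Omega^\bullet\otimes\oo(\g),\iota)$ is the Koszul resolution of the horizontal forms. These descend to $K$.
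\end{proof}

From now on we work in a bounded range of $h$, take $N$ large, and write $U=U_N$.

\subsection{The spectral sequence}
\begin{lemma}\label{ss}
There is a spectral sequence, coming from a finite filtration, with first page $\bigoplus_qH^h(U,\Gr_q\phi)$ and abutment $H^h(U,K)$. After multiplication by $u^{-n^2}$, the first page is the part of length $n$ of the right-hand side of \eqref{goal}, as a bigraded vector space.
\end{lemma}
\begin{proof}
We have $\gr^F\cB=\oo_U[\tau]$, where $\tau$ is the symbol of $\partial_t$. A vector field $\xi$ on $U$ acts on it by $-\xi(W)\tau$. Hence $\Gr_q\cB\cong K$ for all $q\leq0$.

On $\gr^F\cB$, the element $t$ acts as $W$. The element $t\tau$ acts as $-\frac13$ times the Euler vector field of $(x_1,x_2,x_3)$. By (V2), $\gr^F\sV^{>0}\cB$ is therefore coherent over $\Sym T_U$. The Koszul complex of a coherent graded $\Sym T_U$-module is exact in high degrees. So we may fix $q_0\leq0$ such that $\Gr_q\sV^{>0}\cB$ and $\Gr_q\phi$ are acyclic for all $q\leq q_0$.

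Thus $K\simeq\Gr_{q_0}(\cB/\sV^{>0}\cB)$, and $\sV$ induces a finite filtration on this complex. By (V1) its graded pieces are
\[\Gr_{q_0}\gr_\sV^{\alpha-i}\cB\cong\Gr_{q_0+i}\gr_\sV^\alpha\cB,\qquad -1<\alpha\leq0,\quad i\geq0 .\]
This gives the spectral sequence.

Let $\mathbb T$ act on $\cB$ with $\delta$ invariant and $\partial_t$ of weight $\kappa^{-1}$. Under the identifications above, a class of weight $\omega$ in $H^h(U,\Gr_q\phi)$ has $w=\omega\kappa^{-q}$. For $\xi\in\operatorname{Lie}\mathbb T$ we have
\[\xi\delta=-\xi(W)\partial_t\delta=-\langle\kappa,\xi\rangle\,\partial_tt\,\delta .\]
It follows that on all of $\cB$, the derivative of the $\mathbb T$-action and the action of $\xi$ as a vector field differ by $\langle\kappa,\xi\rangle\partial_tt$.

By Theorem~\ref{cited}(a), the cohomology modules of $\nu_*\phi$ are pure with trivial monodromy, so $\partial_tt$ acts on them by zero. On these modules the $\mathbb T$-action is therefore the unique one that integrates the action of vector fields. On direct images of constant sheaves this is the geometric action.

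Finally, $H^h(U,\Gr_q\phi)=H^h(Y/\!\!/G,\Gr_q\nu_*\phi)$. We compute the right-hand side from Theorem~\ref{cited}(a). The summand $\Delta_{k*}\Q_{\C^3}\otimes u^j$ contributes the $p$-forms on $\C^3$ with their geometric weight $\omega$, with $h=p+2j$ and $q=p+j$. These are the bidegrees in \eqref{goal}. The claim follows since $\Gr$ commutes with external products and finite direct images.
\end{proof}

\subsection{Degeneration}
The Hall product makes $\mathbf G=\bigoplus_nH^\bullet(\Gr\Phi_n)$ an algebra.

\begin{lemma}\label{gen}
The algebra $\mathbf G$ is generated by $\mathbf G_1$.
\end{lemma}
\begin{proof}
Let $n\geq2$. By Theorem~\ref{cited}(a), $\Phi_n$ is the direct sum of $\mathcal P=\Delta_{n*}\Q_{\C^3}\otimes u^{-1}\Q[u]$ and a summand formed from products of smaller lengths. By induction, the contribution of the latter summand to $\mathbf G_n$ lies in the subalgebra generated by $\mathbf G_1$. It remains to show that the $n$-fold product, followed by the projection to $\mathcal P$, is surjective on $H^\bullet(\Gr(-))$.

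The source of the $n$-fold product is a sum of complexes $\Sigma_*\Q\otimes u^i$, where $\Sigma:(\C^3)^n\to Y/\!\!/G$ is given by diagonal matrices. We have $\Delta_n^*\Sigma_*\Q=\Q_{\C^3}$. Hence
\[\Hom(\Sigma_*\Q\otimes u^i,\ \Delta_{n*}\Q\otimes u^j)=\operatorname{Ext}_{\mathrm{MHS}}^{2(i-j)}(\Q,\Q(i-j)).\]
This vanishes for $i\neq j$. For $i=j$ it is spanned by restriction to the small diagonal. By Theorem~\ref{cited}(b), each summand of $\mathcal P$ receives a nonzero multiple of this restriction from some summand of the source. On $H^\bullet(\Gr(-))$ the restriction is the pullback $\Omega^\bullet((\C^3)^n)\to\Omega^\bullet(\C^3)$, which is surjective.
\end{proof}

Let $B\subset G$ be a Borel subgroup with Lie algebra $\mathfrak b$, and put $\widetilde Y=G\times_B\mathfrak b^3$. Adding the framing gives a projective map $\pi:\widetilde U\to U$ from the non-commutative nested Quot scheme of complete flags. The variety $\widetilde U$ is smooth, $\dim U-\dim\widetilde U=n(n-1)$, and $W\circ\pi=0$.

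\begin{prop}\label{degen}
The spectral sequence of Lemma~\ref{ss} degenerates at its first page. The Gysin map $H^\bullet(\widetilde U,\Omega^\bullet)\to H^\bullet(U,K)$ is surjective.
\end{prop}
\begin{proof}
Put $\mathcal A=\pi_*\Q_{\widetilde U}\otimes u^{n(n-1)}$. Push the trace $\mathcal A\to\Q_U$ forward along the graph of $W$. Since $W\circ\pi=0$, the source is then supported on $t=0$, and its $\sV^0$ is $\mathcal A$ itself. By (V3) we obtain morphisms of filtered complexes
\[\mathcal A\longrightarrow\sV^0\cB\longrightarrow\gr^0_\sV\cB\subset\phi .\]
By the definition of the Hall product, $\nu_*$ of the composite is the $n$-fold product in $\Phi$, up to the twist by $u^{n^2}$. Lemma~\ref{gen} shows that $H^\bullet(U,\Gr_q\mathcal A)\to H^\bullet(U,\Gr_q\phi)$ is surjective for every $q$.

Every class in $H^\bullet(U,\Gr_q\phi)$ therefore lifts to $H^\bullet(U,\Gr_q\sV^0\cB)$. Applying $\partial_t^{\,q-q_0}$ lifts it to $H^\bullet(U,\Gr_{q_0}\sV^{q_0-q}\cB)$, which is the corresponding step of the filtration. So every class on the first page is a permanent cycle, and all differentials vanish.

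The composite $\Gr_q\mathcal A\to\Gr_q\cB\to K$ is induced by the trace, so it is the Gysin map. We have just seen that its images span every graded piece of $H^\bullet(U,K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fock}]
Lemmas~\ref{approx} and~\ref{ss} and Proposition~\ref{degen} give \eqref{goal}. So in each length, degree and parity, the two sides of the theorem are finite-dimensional representations of $\SL_4$ with the same character.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{deformed}]
Surjectivity is part of Proposition~\ref{split}. Let $\operatorname{ch}$ denote the character of the given reductive group, recording also length, degree and parity. The determinant of $\varphi$ identifies $\beta$ with $\C f$. Proposition~\ref{split} and Theorem~\ref{fock} therefore give
\[\operatorname{ch}\Big(\bigoplus_nH(\bF_n^\varphi)\Big)\cdot\operatorname{ch}\Sym\Big(\bigoplus_kf^k\E_k\Big)=\operatorname{ch}\Sym\Big(\bigoplus_k\E_k\Big).\]
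The second factor is a power series in the length variable with constant term $1$, so it is invertible. The character of $\Sym(\bigoplus_k\E_k/f^k\E_k)$ satisfies the same equation as the first factor. The two characters are therefore equal.
\end{proof}

\subsection{Length two}
\begin{lemma}\label{onto}
The Hall product $\mu:\bH_1^{\otimes n}\to\bH_n$ is surjective on cohomology.
\end{lemma}
\begin{proof}
Let $\cC'$ be the complex on $G\times_B\mathfrak b^4$ induced from $(\Omega^\bullet_{\mathfrak b^3}\otimes\oo(\mathfrak b),\iota)$. Restriction to the fibres over $G/B$ gives a map $\gamma:\cC_{\widetilde Y}\to\cC'$. It is a quasi-isomorphism. Indeed, the forms along $G/B$ make up the Koszul complex of the regular section that cuts $G\times_B\mathfrak b$ out of $G/B\times\g$.

The wedge product makes each of $\cC_Y$, $\cC_{\widetilde Y}$ and $\cC'$ self-dual up to shift and sign. The transpose of the pullback $\cC_Y\to\cC_{\widetilde Y}$ is the Gysin map $\pi_*$. The transpose of the restriction $\cC_Y\to\cC'$ is wedging with the top conormal form, followed by the trace. Hence, up to sign,
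\[\mu=\pi_*\circ\gamma^t\circ\rho^* .\]
The map $\gamma^t$ is a quasi-isomorphism. The pullback $\rho^*$ from $\bH_1^{\otimes n}$ to the invariant cohomology of $\cC'$ is an isomorphism, by the weight argument of Proposition~\ref{strata} for a regular cocharacter. Finally, $\pi_*$ commutes with contractions, so on horizontal forms it induces the Gysin map of $\widetilde U\to U$. The argument of Lemma~\ref{approx} applies to $\widetilde Y$ as well. Hence $\pi_*$ is surjective by Proposition~\ref{degen}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{two}]
Take $R=R'=\C$ and $\varphi=0$. In exterior degree $1$ the complex $\bE_1$ vanishes. So its connecting map
\[\gr^0\bE_1\to\gr^1\bE_1[1]\cong\bH_1[1]\]
is an isomorphism. Apply the filtered map $a_{0,1,1}$. By Lemma~\ref{assoc} and Proposition~\ref{strata}, the connecting map $\gr^1\bE_2\to\gr^2\bE_2[1]$ in exterior degree $2$ is a shift of
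\[\pm\mu:\bH_1\otimes\bH_1\to\bH_2 .\]
Since $\bE_2$ vanishes in exterior degree $2$, the remaining piece $\bF_2^2\cong\DD\bH_2$ is the fibre of $\mu$. By Lemma~\ref{onto}, its cohomology is the kernel of the surjection $\E\otimes\E\to H(\bH_2)$. The dimension formula follows from $H(\bH_2)\cong\Sym^2\E\oplus\E$.
\end{proof}

\end{document}
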